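# Scalar curvature and the volume of hyperbolic manifolds with particles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a closed hyperbolic 3-manifold with particles (cone singularities of angles at most $\pi$) is the unique metric of least volume among all metrics with scalar curvature at least $-6$ and no larger cone angles. Without particles, this is a consequence of Perelman's work. We deduce a sharp volume bound for Riemannian polyhedra modelled on a non-obtuse hyperbolic polyhedron, and for convex cores of hyperbolic manifolds with particles. The proof does not use the Ricci flow. It relies on a three-dimensional analogue of minimal Lagrangian maps.

## 1. Introduction

Let $M$ be a closed, connected, oriented 3-manifold, and let $\Sigma\subset M$ be a disjoint union, possibly empty, of circles and trivalent graphs. We assign an angle $\theta_j\in(0,\pi]$ to each circle and each edge of $\Sigma$. We consider Riemannian metrics with cone singularities of these angles along $\Sigma$, and call them *metrics with particles* (see Definition 2.1). We set $\operatorname{scal}^-=\max(-\operatorname{scal},0)$ and
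$$I(g)=\int\Big(\frac{\operatorname{scal}_g^-}{6}\Big)^{3/2}d\mathrm{vol}_g .$$
Thus $I(g)\le \operatorname{Vol}(g)$ if $\operatorname{scal}_g\ge-6$, with equality if $g$ is hyperbolic.

### 1.1. Hyperbolic manifolds with particles

Much of hyperbolic geometry survives in the presence of particles. Closed hyperbolic manifolds with particles are determined by their topology and angles, by theorems of Kojima [Ko] and Weiss [W2]. Quasifuchsian manifolds with particles have a good deformation theory [MS, LS]. Chen and Schlenker [CS] extended to their ends both the grafting parametrization and the foliation by constant curvature surfaces.

A non-singular hyperbolic metric has a property that goes beyond rigidity: it minimizes volume under a lower bound on curvature. Our main result is that this remains true with particles, under a bound on the scalar curvature only.

**Theorem 1.1.** *Let $g_0$ be a hyperbolic metric with particles on $(M,\Sigma)$, with angles $\theta_j^0\le\pi$. Let $g$ be any metric with particles on $(M,\Sigma)$, with angles $\theta_j\le\theta_j^0$. Then*
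$$I(g)\ge \operatorname{Vol}(g_0).$$
*In particular, if $\operatorname{scal}_g\ge -6$ then $\operatorname{Vol}(g)\ge\operatorname{Vol}(g_0)$, with equality only if $g$ is isometric to $g_0$.*

For $\Sigma=\emptyset$ this is the three-dimensional case of a conjecture of Schoen [Sc]. It follows from the Ricci flow with surgery [Pe, AST]. Under a bound on the Ricci curvature it is due to Besson, Courtois and Gallot [BCG]. McCormick [Mc] recently obtained versions for manifolds with boundary and for the renormalized volume.

When all the $\theta_j^0$ are of the form $2\pi/k$, one can reduce to the non-singular case by passing to a finite cover (see [LM] for the smoothing of edges). For other angles there is no such cover, and the theorem is new as far as we know. Our proof is elliptic, also when $\Sigma=\emptyset$.

We do not know whether Theorem 1.1 holds for angles in $(\pi,2\pi)$. In that range even global rigidity is open, see [Yo].

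### 1.2. Polyhedra

Gromov's dihedral rigidity problem [Gr] compares a Riemannian polyhedron of non-negative scalar curvature with a Euclidean one, see [Li, Br, WXY, Bi]. When the model is a compact hyperbolic polyhedron, the comparison takes the form of a volume inequality.

**Theorem 1.2.** *Let $P\subset\mathbb H^3$ be a compact convex polyhedron with dihedral angles at most $\pi/2$. Let $g$ be a Riemannian metric defined near $P$. Suppose that the faces of $P$ are mean convex for $g$, and that at each point of each edge the dihedral angle for $g$ is at most the hyperbolic one. Then $I(g|_P)\ge\operatorname{Vol}_{\mathbb H^3}(P)$. In particular, $\operatorname{Vol}_g(P)\ge\operatorname{Vol}_{\mathbb H^3}(P)$ if $\operatorname{scal}_g\ge-6$.*

Reflections reduce this to the closed case when $P$ is a Coxeter polyhedron, but not otherwise.

### 1.3. Convex cores

A convex co-compact manifold with particles is the union of its compact convex core and of finitely many hyperbolic ends with particles, in the sense of [CS]. The next statement extends to this setting a theorem of Storm [Sto], conjectured by Bonahon.

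**Theorem 1.3.** *Let $N$ be a compact oriented 3-manifold with boundary, and let $\Sigma$ be a union of disjoint properly embedded arcs. Let $g_0$ be a hyperbolic metric with particles of angles less than $\pi$ on $(N,\Sigma)$, with totally geodesic boundary orthogonal to $\Sigma$. Then the convex core of any convex co-compact metric with the same particles and angles on the interior of $N$ has volume at least $\operatorname{Vol}(g_0)$.*

### 1.4. Minimal Lagrangian maps in dimension three

All three results follow from an estimate for equivariant maps.

**Theorem 1.4.** *Suppose that $\Sigma$ is a link, and let $g$ be a metric with particles of angles $\theta_j$. Let $\rho:\pi_1(M\setminus\Sigma)\to\operatorname{Isom}^+(\mathbb H^3)$ send the $j$-th meridian to a rotation of finite order and of angle $\theta_j'\in[\theta_j,\pi]$. If $f_0:\widetilde{M\setminus\Sigma}\to\mathbb H^3$ is a $\rho$-equivariant Lipschitz map, then*
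$$\Big|\int_{M\setminus \Sigma} f_0^*\mathrm{vol}\Big|\le I(g).$$

The main tool of [CS] is the minimal Lagrangian map between two cone surfaces, constructed by Toulisse [To]. Minimal Lagrangian maps are critical points of the $L^1$-energy, the integral of the sum of the singular values of $df$ (see [TV, BMS]). They preserve area.

We use the same energy in dimension three. Write $df=RB$, with $R$ a linear isometry and $B$ symmetric with eigenvalues $\sigma_1\ge\sigma_2\ge\sigma_3\ge0$. Where $df$ is invertible, the Euler–Lagrange equation is $\operatorname{div}R=0$, and it implies
$$2(\sigma_1\sigma_2+\sigma_2\sigma_3+\sigma_3\sigma_1)\le-\operatorname{scal}_g .$$
So a smooth critical point does not increase volume if $\operatorname{scal}_g\ge-6$. However, minimizers may jump, drop rank, or open a hole along a particle. We therefore regularize the energy, in a way which preserves the inequality in the limit.

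Several ingredients have precedents. The inequality above is a relative of the Bochner formulas of Eells–Sampson [ES] and Stern [St], and of the scalar constraint in massive gravity [DMZ]. Our regularization produces the operator of Abreu's equation [Ab]. The control of Jacobians by the isoperimetric inequality goes back to Müller [Mü].

### 1.5. Outline of the paper

Section 2 contains background material. In Section 3 we minimize the regularized energy and study the minimizers near the particles. In Section 4 we estimate their Jacobian and prove Theorem 1.4. Theorems 1.1, 1.2 and 1.3 are proved in Section 5.

## 2. Background material

### 2.1. Metrics with particles

In cylindrical coordinates $(r,\varphi,z)$, we write $k=O_2(r)$ if the tensor $k$ satisfies $|k|+r|\nabla k|+r^2|\nabla^2k|\le Cr$, locally uniformly in $z$.

**Definition 2.1.** A *metric with particles* of angles $\theta_j$ is a smooth metric $g$ on $M\setminus\Sigma$, bi-Lipschitz to a smooth metric on $M$, with the following properties.

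1. Each circle and each edge has a tubular neighborhood with coordinates $(r,\varphi,z)$, $\varphi\in\mathbb R/\theta_j\mathbb Z$, in which $g=dr^2+r^2d\varphi^2+dz^2+O_2(r)$. Along a circle these coordinates close up by a screw motion.
2. Near each vertex, $g=ds^2+w(s)^2h$, where $h$ is the double of a spherical triangle and $w$ is smooth and odd with $w'(0)=1$. There the coordinates in (1) are Fermi coordinates.

Hyperbolic cone-manifolds with angles at most $\pi$ are of this type.

**Lemma 2.2.** *Suppose that $\Sigma$ is a link. Then there are metrics with particles $g'$ which are flat near $\Sigma$, have strictly smaller angles than $g$, and have $I(g')$ arbitrarily close to $I(g)$.*

*Proof.* Cut off the term $O_2(r)$ in the region $r\le s$. The scalar curvature there is $O(1/r)$ before and after, so $I$ changes by $O(s^{1/2})$. Then replace $r^2d\varphi^2$ by $(1-\eta\beta(r))^2r^2d\varphi^2$, where $\beta$ equals $1$ near $0$ and is supported in the flat region. The curvature changes by $O(\eta)$. ∎

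### 2.2. Hyperbolic metrics with particles

**Lemma 2.3.** *A metric with particles of constant curvature $-1$ is a hyperbolic cone-manifold structure.*

*Proof.* Near a vertex we must have $w=\sinh$. Near an edge or a circle, the developing map extends to the metric completion. So the holonomy $\gamma$ of a meridian fixes the image of the particle.

Rescale $g$ by $r(x)^{-2}$ at points $x$ tending to the particle. The rescaled metrics converge to the flat cone, and the developing maps converge with them. Hence $\gamma$ is a rotation of angle $\theta_j$, and the distance $\varrho$ from the developed point to its axis satisfies $\varrho/r\to1$ and $\nabla\varrho-\partial_r\to0$. Following the gradient lines of $\varrho$ gives $g=d\varrho^2+\sinh^2\!\varrho\,d\varphi^2+\cosh^2\!\varrho\,dz^2$, with $\varphi\in\mathbb R/\theta_j\mathbb Z$. ∎

**Theorem 2.4** ([HK, W1] and [Ko, W2]). *Consider a closed oriented hyperbolic cone-manifold with angles at most $\pi$.*

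1. *All nearby angles in $(0,\pi]$ are realized by nearby structures. By the Schläfli formula, the volume is continuous and strictly decreasing in each angle.*
2. *Any hyperbolic cone-manifold structure on the same pair $(M,\Sigma)$ with the same angles is isometric to it.*

Part (2) is used only for the equality case of Theorem 1.1.

### 2.3. Equivariant maps

Suppose that $\Sigma$ is a link. For a $\rho$-equivariant map $f$, the norm $|df|$, the singular values $\sigma_1\ge\sigma_2\ge\sigma_3$ of $df$ and the Jacobian $J$ are functions on $M\setminus\Sigma$. We set $\operatorname{Vol}(f)=\int J$. Since $\Sigma$ has codimension two, a function on $M\setminus\Sigma$ with gradient in $L^p$, $p\geq 2$, belongs to $W^{1,p}(M)$.

**Lemma 2.5.** *If $f_0,f_1$ are $\rho$-equivariant and $|df_0|,|df_1|\in L^6$, then $\operatorname{Vol}(f_0)=\operatorname{Vol}(f_1)$. If moreover $\rho$ fixes a point at infinity, this number is $0$.*

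*Proof.* The function $d(f_0,f_1)$ is in $W^{1,6}(M)$, so it is bounded. The geodesic homotopy gives $f_1^*\mathrm{vol}-f_0^*\mathrm{vol}=d\omega$, with $|\omega|\le C(|df_0|+|df_1|)^2\in L^3$. There are cut-off functions vanishing near $\Sigma$ and tending to $1$, whose gradients tend to $0$ in $L^{3/2}$. Stokes' formula gives the first claim.

For the second, compose $f_0$ with the geodesic flow towards the fixed point for time $1$. This preserves equivariance and multiplies the Jacobian by $e^{-2}$. ∎

### 2.4. Doubling

**Lemma 2.6** (Miao [Mi, Section 3]). *Let $(N,g)$ be a compact Riemannian manifold with mean convex boundary. On its double there are metrics $g_\delta$ which agree with the doubled metric outside the $\delta$-neighborhood of $\partial N$, converge to it uniformly, and have scalar curvature bounded below independently of $\delta$. In particular $I(g_\delta)\to 2I(g)$.*

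The construction is local along $\partial N$: one mollifies the metric in the normal variable. In a region where the doubled metric is already smooth, it can be left unchanged.

## 3. The regularized $L^1$-energy

In this section and the next we work in the setting of Theorem 1.4. By Lemma 2.2, we may assume that $g$ is flat near $\Sigma$ and that $\theta_j<\theta'_j\le\pi$. In particular the Ricci curvature of $g$ is bounded. By Lemma 2.5, we may assume that $\rho$ fixes no point at infinity. Integrals are over $M\setminus\Sigma$ unless otherwise stated.

### 3.1. The functional and its minimizers

For $0<\varepsilon\le1/2$, set
$$t(\sigma)=\frac{\sigma}{\varepsilon+\sqrt{\varepsilon^2+\sigma^2}}+\varepsilon^2\sigma,\qquad \Phi(df)=\sum_{i=1}^3\int_0^{\sigma_i}t(\sigma)\,d\sigma,\qquad \mathcal E(f)=\int\Phi(df).$$
The function $t$ is smooth and odd. It satisfies $\varepsilon^2\le t'\le1/\varepsilon$, and $t(\sigma)\ge1/3$ for $\sigma\ge\varepsilon$. On compact subsets of $(0,\infty)$,
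$$t(\sigma)=1-\varepsilon/\sigma+O(\varepsilon^2)\quad\text{in }C^1. \tag{1}$$

The function $\Phi$ is smooth on $3\times3$ matrices. Write $t_i=t(\sigma_i)$. The eigenvalues of $D^2\Phi$ are the numbers $t'(\sigma_i)$ and $(t_i\pm t_j)/(\sigma_i\pm\sigma_j)$. Hence
$$\varepsilon^2\le D^2\Phi\le1/\varepsilon. \tag{2}$$

Choose orthonormal bases $(e_i)$ and $(e'_i)$ with $df(e_i)=\sigma_ie_i'$. The tensor $T=D\Phi(df)$ is given by $Te_i=t_ie'_i$. Thus $T=T_0+\varepsilon^2df$, where $T_0$ has operator norm at most $1$.

**Lemma 3.1.** *The functional $\mathcal E$ has a minimizer $f=f_\varepsilon$ among $\rho$-equivariant maps. It is continuous and locally in $W^{2,2}$ on $\widetilde{M\setminus\Sigma}$. It satisfies $\operatorname{div}T=0$ and*
$$\int |df|+\varepsilon^2|df|^2\le C, \tag{3}$$
*with $C$ independent of $\varepsilon$.*

*Proof.* Since $\rho$ fixes no point at infinity, the displacement function of a finite generating set is proper on $\mathbb H^3$. As for harmonic maps [Co], a minimizing sequence is therefore bounded in $W^{1,2}_{loc}$. By convexity of $\Phi$, a weak limit is a minimizer. The inequality $\mathcal E(f)\le\mathcal E(f_0)$ gives (3).

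Let $h$ be the harmonic map with the same boundary values as $f$ on a small ball $B_s$. Comparing $h$ with the geodesic midpoint of $f$ and $h$, and then $f$ with $h$, we get
$$\int_{B_s}(|df|-|dh|)^2\le2\int_{B_s}\big(|df|^2-|dh|^2\big)\le C\varepsilon^{-2}\int_{B_s}|dh|.$$
With the interior gradient estimate for $h$, this gives, for $s'<s$ and any $\eta>0$,
$$\int_{B_{s'}}|df|^2\le C\big((s'/s)^3+\eta\big)\int_{B_s}|df|^2+C_{\eta,\varepsilon}\,s^3.$$
By the usual iteration lemma and Morrey's theorem, $f$ is Hölder continuous.

In charts, $f$ is now a continuous weak solution of a system with natural quadratic growth, which is uniformly elliptic by (2). Such solutions are in $W^{2,2}_{loc}$, see [Gi, Chapter II]. ∎

### 3.2. The Bochner formula

Let $S$ be a section of $\operatorname{Hom}(TM,f^*T\mathbb H^3)$. We set
$$Q(S)=\sum_{i,j}\big\langle(\nabla_iT)e_j,(\nabla_jS)e_i\big\rangle,\qquad E=Q(df).$$
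Since $\nabla df$ is symmetric, $E=\sum_iD^2\Phi(\nabla_idf,\nabla_idf)$. By (2),
$$\varepsilon^2|\nabla df|^2\le E,\qquad |\nabla T|^2\le E/\varepsilon. \tag{4}$$

**Lemma 3.2.** *Let $S\in W^{1,2}$ have compact support in $M\setminus\Sigma$, and suppose that $Se_i=s_ie'_i$. Then*
$$\int Q(S)+\sum_i \operatorname{Ric}(e_i,e_i)\,t_is_i+\sum_{i\ne j}\sigma_it_i\,\sigma_js_j=0. \tag{5}$$

*Proof.* Integrate by parts, commute the two derivatives of $T$, and use $\operatorname{div}T=0$. This gives
$$\int Q(S)=-\int\sum_{i,j}\big\langle \operatorname{Ric}(e_i,e_j)Te_j+\mathcal R(df e_j,df e_i)Te_j,\ Se_i\big\rangle,$$
where $\mathcal R(u,v)w=\langle u,w\rangle v-\langle v,w\rangle u$ is the curvature of $\mathbb H^3$. Evaluating in the bases $(e_i)$ and $(e_i')$ gives (5). The tensors $df$, $T$ and $S$ are in $W^{1,2}_{loc}\subset L^6_{loc}$, so the computation is justified by approximation. ∎

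### 3.3. Behavior near the particles

For small $s$, let $\chi_s$ be equal to $0$ for $r\le s^2$, equal to $1$ for $r\ge s$, and affine in $\log r$ in between. Then $|\nabla\chi_s|\le2/(r|\log r|)$. Recall the two-dimensional Hardy inequality $\int v^2/(r\log r)^2\le C\|v\|_{W^{1,2}}^2$. It shows that
$$\int|\nabla\chi_s|^2v^2\to0\quad(s\to0)\qquad\text{for all }v\in W^{1,2}, \tag{6}$$
both on a cross-section $\{z=\text{const}\}$ of a tube and on $M$.

The next lemma is the place where the bound on the angles is used.

**Lemma 3.3.** *For fixed $\varepsilon$, we have $\int|\nabla\chi_s|^2|df|^2\to0$ as $s\to0$.*

*Proof.* We work in a flat tube $\{r<r_0\}$ of angle $\theta$. There $f(r,\varphi+\theta,z)=\gamma f(r,\varphi,z)$, where $\gamma$ is a rotation of angle $\theta'$, and $q=\theta/\theta'<1$. In this proof, constants may depend on $\varepsilon$.

**Step 1: the derivative along the particle.** Let $V=\beta(r)\partial_z$, where $\beta$ equals $1$ near $0$ and is supported in the tube. Let $f^h$ be the composition of $f$ with the flow of $V$ for time $h$. This flow is isometric near $\Sigma$. A change of variables shows that $h\mapsto\mathcal E(f^h)$ is $C^2$. It is minimal at $0$, so $\mathcal E(f^h)\le\mathcal E(f)+Ch^2$.

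Let $(f_\tau)_{0\le\tau\le1}$ be the geodesic homotopy from $f$ to $f^h$. By the Jacobi equation,
$$\partial_\tau^2\,\Phi(df_\tau)=D^2\Phi(\nabla_\tau df_\tau,\nabla_\tau df_\tau)+\sum_i\sigma_it_i\,|\partial_\tau f_\tau\wedge e_i'|^2\ \ge\ \varepsilon^2|\nabla\partial_\tau f_\tau|^2,$$
where $\sigma_i,t_i,e'_i$ refer to $f_\tau$. Since $\mathcal E(f_{1/2})\ge\mathcal E(f)$,
$$\varepsilon^2\int_0^1\min(\tau,1-\tau)\int|\nabla\partial_\tau f_\tau|^2\,d\tau\le\mathcal E(f)+\mathcal E(f^h)-2\mathcal E(f_{1/2})\le Ch^2.$$
Divide by $h^2$ and let $h\to0$ on compact subsets of $M\setminus\Sigma$. We obtain $\nabla(df(V))\in L^2$.

After decreasing $r_0$, we thus have $\nabla_zdf\in L^2$ on the tube. Hence $|\partial_zf|\in W^{1,2}$, and $F=(\nabla_zT)\partial_z$ is in $L^2$. By (6), $\int|\nabla\chi_s|^2|\partial_zf|^2\to0$.

**Step 2: a Wirtinger inequality.** Let $c:\mathbb R\to\mathbb H^3$ satisfy $c(\varphi+\theta)=\gamma c(\varphi)$. We claim that there is a point $o$ on the axis of $\gamma$ such that
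$$\int_0^\theta d(c,o)^2\,d\varphi\le q^2\int_0^\theta|c'|^2\,d\varphi. \tag{7}$$
Choose $o$ to minimize the left-hand side, and let $v=\exp_o^{-1}c$. Then $|v|=d(c,o)$ and $|v'|\le|c'|$.

The component of $v$ along the axis is $\theta$-periodic, and it has mean zero by the choice of $o$. Its frequencies are therefore at least $2\pi/\theta$ in absolute value. The normal component has frequencies $(\pm\theta'+2\pi k)/\theta$, $k\in\mathbb Z$. These are at least $\theta'/\theta$ in absolute value, because $\theta'\le\pi$. This proves (7).

**Step 3: the transverse derivatives.** Fix a generic value of $z$. Let $D_s$ be the disk $\{r<s\}$ in the corresponding cross-section, let $d^\perp f$ be the differential of $f$ along it, and set $W(s)=\int_{D_s}|d^\perp f|^2$. On the cross-section, the equation $\operatorname{div}T=0$ reads $\operatorname{div}^\perp T=-F$.

For a generic $s$, choose $o$ as in Step 2 for the curve $f|_{\partial D_s}$, and set $\delta=d(f,o)$. Test the equation on $D_s$ against the gradient of $\frac12d(\cdot,o)^2$ at $f$. This gradient is equivariant and has norm $\delta$. There is no contribution from the cone point, by (6) applied to $\delta$.

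The Hessian of $\frac12d(\cdot,o)^2$ has eigenvalues in $[1,1+\delta]$, and $T=T_0+\varepsilon^2df$ with $T_0$ bounded. So for any $\eta>0$,
$$(1-\eta)W(s)\le\int_{\partial D_s}|\partial_rf|\,\delta+C\int_{\partial D_s}\delta+C_\eta\int_{D_s}\big(1+\delta+|F|\delta\big).$$
By (7), the first term on the right is at most $\frac q2sW'(s)$. Also by (7), and by the Poincaré inequality,
$$\int_{\partial D_s}\delta^2\le s^2W',\qquad\int_{D_s}\delta^2\le Cs^2(W+sW').$$
The remaining terms are therefore at most $\eta(W+sW')+C_\eta s^2(1+\|F\|^2)$, where $\|F\|$ is the $L^2$ norm on $D_{r_0}$.

Fix $q'\in(q,1)$ and take $\eta$ small. We obtain
$$W\le\tfrac{q'}2\,sW'+Cs^2(1+\|F\|^2).$$
Since $2/q'>2$, integrating this inequality gives $W(s)\le Cs^2\big(1+\|F\|^2+W(r_0)\big)$.

Integrating in $z$, we get $\int_{r<s}|d^\perp f|^2\le Cs^2$. Summing over dyadic annuli, $\int|\nabla\chi_s|^2|d^\perp f|^2\le C/|\log s|$. With Step 1, the lemma follows. ∎

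### 3.4. Uniform estimates

Let $a=\sigma_1\sigma_2$. This function bounds the factor by which $f$ multiplies areas.

**Proposition 3.4.** *There is a constant $C$, independent of $\varepsilon$, such that*
$$\int E+a^{3/2}\le C.$$
*Moreover $|df|\in L^6$, and $\operatorname{Vol}(f)=\operatorname{Vol}(f_0)$.*

*Proof.* Apply (5) to $S=\chi_s^2df$. We get
$$\int\chi_s^2\big(E+t_2\sigma_2\sigma_1^2\big)\le C\int|T||df|+2\int\chi_s|\nabla\chi_s||\nabla T||df|.$$
The first term on the right is bounded by (3). By (4), the second is at most
$$\tfrac12\int\chi_s^2E+2\varepsilon^{-1}\int|\nabla\chi_s|^2|df|^2.$$
Let $s\to0$ and use Lemma 3.3. This gives $\int E+t_2\sigma_2\sigma_1^2\le C$.

Where $\sigma_2\ge\varepsilon$, we have $a^{3/2}\le\sigma_1^2\sigma_2\le3t_2\sigma_2\sigma_1^2$. Elsewhere $a^{3/2}\le\varepsilon\sigma_1^{3/2}\le\sigma_1+\varepsilon^2\sigma_1^2$, and (3) applies.

Finally, (4) shows that $|df|\in W^{1,2}(M)\subset L^6$. The last claim follows from Lemma 2.5. ∎

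## 4. The Jacobian of a minimizer

Set
$$m=|J|^{1/3},\qquad u=\sigma_1+\sigma_2+\sigma_3.$$
Fix a large integer $N$, and let $\Lambda=3N4^N$. Let $\zeta(u)$ be equal to $1$ for $u\le\Lambda$, equal to $0$ for $u\ge e^N\Lambda$, and affine in $\log u$ in between. Thus $|u\zeta'|\le1/N$. We use the weight
$$\psi=(m-1/N)_+\,\zeta(u)^2.$$
As a function of $df$, it is Lipschitz and supported in a compact set of invertible matrices. On that set we write $df=RB$ as in Section 1.4. Then $\psi R$, extended by zero, is bounded and locally in $W^{1,2}$.

### 4.1. The pointwise inequality

**Lemma 4.1.** *There is a constant $C_N$ such that, for $\varepsilon$ small enough, almost everywhere,*
$$Q(\psi R)\ge-\big(2N^{-2}+C_N\sqrt\varepsilon\big)E.$$

*Proof.* Almost everywhere on $\{\psi=0\}$ we have $Q(\psi R)=0$. So we work at a point where $\psi>0$, and implied constants may depend on $N$. Set
$$A_{kj\alpha}=\langle R^{-1}(\nabla_kR)e_j,e_\alpha\rangle,\qquad B_{kj\alpha}=\langle(\nabla_kB)e_j,e_\alpha\rangle.$$
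The first tensor is skew in $j,\alpha$, and the second is symmetric. Since $T=R\,t(B)$,
$$\langle(\nabla_kdf)e_j,Re_\alpha\rangle=\sigma_jA_{kj\alpha}+B_{kj\alpha},\qquad \langle(\nabla_kT)e_j,Re_\alpha\rangle=t_jA_{kj\alpha}+t_{j\alpha}B_{kj\alpha}.$$
Here $t_{j\alpha}$ is the divided difference of $t$ at $\sigma_j,\sigma_\alpha$. By (1),
$$t_j=1+O(\varepsilon),\qquad t_{j\alpha}=\frac{\varepsilon}{\sigma_j\sigma_\alpha}+O(\varepsilon^2).$$
The symmetry of $\nabla df$ reads
$$\sigma_jA_{kj\alpha}+B_{kj\alpha}=\sigma_kA_{jk\alpha}+B_{jk\alpha}. \tag{8}$$
In particular, $B_{kj\alpha}$ is totally symmetric up to $O(|A|)$.

We write $\approx$ for equality up to $O(\sqrt\varepsilon)\,(|A|^2+\varepsilon|\nabla B|^2)$. Note that $\varepsilon|A||\nabla B|\approx0$. Since $\sum A_{kj\alpha}B_{kj\alpha}=0$, we have
$$E\approx\sum\sigma_jA_{kj\alpha}^2+\varepsilon\sum\frac{B_{kj\alpha}^2}{\sigma_j\sigma_\alpha}. \tag{9}$$
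So for small $\varepsilon$, the errors denoted by $\approx$ are $O(\sqrt\varepsilon)E$. We also have
$$Q(\psi R)\approx\psi\sum_{i,j,\alpha}A_{ij\alpha}A_{ji\alpha}+\sum_j(\nabla_j\psi)X_j,\qquad X_j=\sum_i\big(t_jA_{iji}+t_{ij}B_{iji}\big).$$

*The first sum is non-negative.* The terms with $i=j$ are squares. The terms with $i\ne j$ and $\alpha\in\{i,j\}$ vanish. Let $b=(A_{123},A_{231},A_{312})$. The remaining terms add up to $-2\mathfrak q(b)$, where
$$\mathfrak q(b)=b_1b_2+b_2b_3+b_3b_1.$$
Summing (8) over the cyclic permutations of $(1,2,3)$ gives
$$(\sigma_2+\sigma_3)b_1+(\sigma_3+\sigma_1)b_2+(\sigma_1+\sigma_2)b_3=0.$$
This says that $b$ is $\mathfrak q$-orthogonal to $\sigma=(\sigma_1,\sigma_2,\sigma_3)$. The form $\mathfrak q$ has signature $(+,-,-)$, and $\mathfrak q(\sigma)>0$. Hence $\mathfrak q(b)\le0$.

*The second sum.* The equation $\operatorname{div}T=0$ reads $\sum_i(t_iA_{iij}+t_{ij}B_{iij})=0$. Let $L_j=\nabla_j\log\det B=\sum_iB_{jii}/\sigma_i$. Using $A_{iji}=-A_{iij}$, and then (8), we find
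$$X_j=2\sum_it_{ij}B_{iij}+O(\varepsilon|A|+\varepsilon^2|\nabla B|)=\frac{2\varepsilon L_j}{\sigma_j}+O(\varepsilon|A|+\varepsilon^2|\nabla B|).$$
Write $u_j=\nabla_ju$. We have
$$\nabla_j\psi=\tfrac m3\zeta^2L_j+2(m-1/N)\zeta\zeta'u_j,$$
which is $O(|\nabla B|)$. Completing the square and using $3m\le u$, we obtain
$$\sum_j(\nabla_j\psi)X_j\approx2\varepsilon\sum_j\frac{L_j\nabla_j\psi}{\sigma_j}\ge-2u\,\zeta'^2\;\varepsilon\sum_j\frac{u_j^2}{\sigma_j}.$$
By (8), $u_j=\sum_kB_{kjk}+O(|A|)$. By the Cauchy–Schwarz inequality and (9),
$$\varepsilon\sum_j\frac{u_j^2}{\sigma_j}\approx\varepsilon\sum_j\frac{(\sum_kB_{kjk})^2}{\sigma_j}\le u\,\varepsilon\sum_{j,k}\frac{B_{kjk}^2}{\sigma_j\sigma_k}\le\big(u+O(\sqrt\varepsilon)\big)E.$$
The lemma follows, since $|u\zeta'|\le1/N$. ∎

**Proposition 4.2.** *There is a constant $C$, independent of $N$, such that*
$$\limsup_{\varepsilon\to0}\int\psi^3\le I(g)+CN^{-2}.$$

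*Proof.* Apply (5) to $S=\chi_s\psi R$ and let $s\to0$. The term containing $\nabla\chi_s$ tends to $0$, because $\psi$ is bounded, $\nabla T\in L^2$, and $\|\nabla\chi_s\|_{L^2}\to0$.

On the support of $\psi$ we have $t_i=1+O(\varepsilon)$. By Lemma 4.1 and Proposition 3.4,
$$\int\psi\Big(\operatorname{scal}_g+\sum_{i\ne j}\sigma_i\sigma_j\Big)\le CN^{-2}+C_N\sqrt\varepsilon.$$
By the inequality of arithmetic and geometric means, $\sum_{i\ne j}\sigma_i\sigma_j\ge6m^2\ge6\psi^2$. By Young's inequality, $\psi\operatorname{scal}^-_g\le2\psi^3+4(\operatorname{scal}^-_g/6)^{3/2}$. Hence $4\int\psi^3\le4I(g)+CN^{-2}+C_N\sqrt\varepsilon$. ∎

### 4.2. The volume does not concentrate

Proposition 4.2 says nothing about the region where $df$ is very large. We now show that the signed volume of that region is negligible.

**Lemma 4.3.** *There is a constant $C$, independent of $\varepsilon$ and of $N$, such that for $N$ large enough,*
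$$|\operatorname{Vol}(f)|\le\int_{\{u\le\Lambda\}}|J|+\frac CN.$$

*Proof.* Balls refer to a fixed smooth metric on $M$. Let $U$ be a subset of a small ball, bounded by finitely many pieces of spheres of generic radii. We claim that
$$\Big|\int_UJ\Big|\le C\Big(\int_{\partial U}a\Big)^{3/2}. \tag{10}$$
Suppose first that $f$ is smooth and single-valued on the ball. The degree function of $f|_U$ is an integer-valued function on $\mathbb H^3$. Its integral is $\int_UJ$, and its total variation is at most $C\int_{\partial U}a$. So (10) follows from the Sobolev inequality in $\mathbb H^3$.

A map in $W^{1,6}$ is a limit of smooth maps, with convergence in $W^{1,2}$ on generic spheres, so (10) holds for such maps too. Near $\Sigma$, the map $f$ becomes single-valued on a cyclic branched cover of fixed degree, because the meridians have finite order under $\rho$. We apply the inequality on that cover. This proves (10).

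Let $\mathcal Ma$ be the uncentered maximal function of $a$, and let $O_\lambda$ be the open set $\{\mathcal Ma>\lambda\}$. By the maximal theorem and Proposition 3.4,
$$\sum_{k\geq 0}2^{3k/2}\operatorname{Vol}(O_{2^k})\le C\int a^{3/2}\le C.$$
So there is a $\lambda=2^k$, with $N\le k<2N$, such that $\lambda^{3/2}\operatorname{Vol}(O_\lambda)\le C/N$.

Take a Whitney covering of $O_\lambda$ by balls $B_i$, whose radius $r_i$ is one tenth of the distance from the center to the complement of $O_\lambda$. Each ball $2B_i$ meets a bounded number of the others, and these have comparable radii. Each $20B_i$ contains a point outside $O_\lambda$, so $\int_{2B_i}a\le C\lambda r_i^3$. We can therefore choose a generic concentric ball $B_i'$, between $B_i$ and $2B_i$, with $\int_{\partial B_i'}a\le C\lambda r_i^2$.

The sets $U_i=B_i'\setminus\bigcup_{j<i}B_j'$ form a partition of $O_\lambda$, and $\int_{\partial U_i}a\le C\lambda r_i^2$. By (10),
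$$\Big|\int_{O_\lambda}J\Big|\le C\lambda^{3/2}\sum_ir_i^3\le C\lambda^{3/2}\operatorname{Vol}(O_\lambda)\le\frac CN.$$

Outside $O_\lambda$ we have $a\le4^N$ almost everywhere. At such a point, either $\sigma_3\ge1/N$ and then $u\le3N4^N=\Lambda$, or $\sigma_3<1/N$ and then $|J|\le a/N$. Since $\int a\le C$, the lemma follows. ∎

*Proof of Theorem 1.4.* On $\{u\le\Lambda\}$ we have $m\le\psi+1/N$. By Proposition 3.4 and Lemma 4.3,
$$|\operatorname{Vol}(f_0)|=|\operatorname{Vol}(f_\varepsilon)|\le\Big(\|\psi\|_{L^3}+\frac CN\Big)^3+\frac CN.$$
Let $\varepsilon\to0$, use Proposition 4.2, and then let $N\to\infty$. ∎

## 5. Volume comparison

### 5.1. Closed manifolds with particles

*Proof of Theorem 1.1.* By Theorem 2.4(1), we can increase the angles of $g_0$ slightly, to rational multiples of $\pi$ which are at most $\pi$. The volume changes by an arbitrarily small amount. If $\Sigma$ is a link, the inequality is then Theorem 1.4 applied to the developing map of $g_0$.

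Suppose that $\Sigma$ has vertices. We remove them by a doubling argument. Near each vertex, modify $w$ so that $g=ds^2+s^2h$ for small $s$. This changes $I$ by an arbitrarily small amount.

Now multiply $g$ by $(1+\kappa\beta(s)/s)^4$, where $\beta$ equals $1$ near $0$ and is supported in this flat region, and delete the ball $\{s<\kappa\}$. Where $\beta=1$, the new metric is scalar flat and invariant under $s\mapsto\kappa^2/s$. So two copies glue smoothly along the spheres $\{s=\kappa\}$. We get a closed oriented manifold $\hat M$, with a metric $\hat g$ with particles along a link, and $I(\hat g)\to2I(g)$ as $\kappa\to0$.

Regard the holonomy and the developing map of $g_0$ as a flat $\mathbb H^3$-bundle with a section. Near a vertex, the local holonomy fixes a point $v$ of the fiber. Retract the section radially to $v$ on a small ball around the vertex. This changes its volume by an arbitrarily small amount.

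Put the same bundle and section on both copies, and glue them over each sphere $\{s=\kappa\}$ by the central symmetry of $\mathbb H^3$ about $v$. This symmetry commutes with the local holonomy and reverses orientation. The two copies also have opposite orientations in $\hat M$. We thus obtain an oriented flat bundle, with the same rotation angles along meridians, and a Lipschitz section whose volume is arbitrarily close to $2\operatorname{Vol}(g_0)$. Theorem 1.4 for $\hat g$ gives $I(g)\ge\operatorname{Vol}(g_0)$.

Finally, suppose that $\operatorname{scal}_g\ge-6$ and $\operatorname{Vol}(g)=\operatorname{Vol}(g_0)$. Then $I(g)=\operatorname{Vol}(g)$, so $\operatorname{scal}_g=-6$ and $g$ minimizes $I$. For a variation $k$ with compact support in $M\setminus\Sigma$, the derivative of $I$ is
$$\tfrac14\int\langle\operatorname{Ric}_g+2g,k\rangle.$$
So $g$ has constant curvature $-1$, and it is a hyperbolic cone-manifold structure by Lemma 2.3.

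If $\theta_j<\theta_j^0$ for some $j$, increasing $\theta_j$ slightly would decrease the volume, by Theorem 2.4(1). This contradicts the inequality just proved. Hence $g$ and $g_0$ have the same angles, and they are isometric by Theorem 2.4(2). ∎

### 5.2. Polyhedra

*Proof of Theorem 1.2.* Let $\alpha_e$ be the dihedral angles of $P$. Since they are at most $\pi/2$, all vertices are trivalent. The double of $P$ is a hyperbolic manifold with particles of angles $2\alpha_e\le\pi$.

We modify $g$ so that it becomes flat near the 1-skeleton, with totally geodesic faces and angles $\alpha_e$ there, while the faces stay mean convex. Each step will increase $I$ by an arbitrarily small amount. Lemma 2.6 and Theorem 1.1, applied to the double, then give the result. We denote by $H$ the mean curvature of the faces.

**Step 1: the vertices.** Take affine coordinates $x$ in the Klein model, centered at a vertex, in which $g(0)$ is the Euclidean metric. Let $s=|x|$. Replace the matrix $g(x)$ by $g\big(b(s/s_1)\,x\big)$, where $b$ increases from $0$ on $[0,1]$ to $1$ on $[2,\infty)$. The dihedral angles remain at most $\alpha_e$. On $\{s\le2s_1\}$ we have $\operatorname{scal}=O(1/s_1)$ and $H=O(1)$, so the cost is $O(s_1^{3/2})$.

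For $s\le s_1$ the metric is now $ds^2+s^2h_0$, where $h_0$ is a spherical triangle. Move its angles linearly to the $\alpha_e$, through spherical triangles $h_\tau$, $0\le\tau\le1$. Replace the metric by $ds^2+s^2h_{\tau(s)}$, where $\tau$ goes from $0$ to $1$ as $\log s$ decreases by $L$, and $|s\tau'|+|s^2\tau''|\le C/L$. The faces stay totally geodesic in this region, and $\operatorname{scal}=O(1/(Ls^2))$. The cost is $O(L^{-1/2})$.

**Step 2: the edges.** Along an edge $e$ there are coordinates, with $0\le\varphi\le1$, in which the metric is
$$dr^2+\alpha(z)^2r^2d\varphi^2+dz^2+O_2(r),\qquad\alpha(z)\le\alpha_e.$$
Close to the vertices, the remainder vanishes and $\alpha=\alpha_e$. Cut off the remainder in $\{r_1\le r\le2r_1\}$, so that it vanishes for $r\le r_1$. In $\{r\le2r_1\}$ we have $\operatorname{scal}=O(1/r)$ and $H=O(1)$, uniformly in $r_1$. The cost is $O(r_1^{1/2})$.

**Step 3: the mean curvature.** Extend $r$ to a smooth function comparable to the distance to the 1-skeleton. On each face $F$ we have $H\ge-\kappa_F$, for a function $\kappa_F\ge0$ which vanishes for $r\le r_1/2$ and satisfies $|\nabla^j\kappa_F|\le Cr^{-j}$ for $j\le2$. We can take $\kappa_F$ to be a sum of two terms:

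- one supported in $\{s_1/2\le s\le3s_1\}$, with $C$ independent of all parameters;
- one supported in $\{r\le3r_1\}$, with $C$ independent of $r_1$.

Let $x_F\ge0$ be a defining function of $F$. Multiply the metric by $v^4$, where
$$v=1-C'\sum_Fx_F\,\kappa_F\,\beta(x_F/r).$$
Here $\beta$ equals $1$ near $0$, and its support is so small that the $F$-th term vanishes near the other faces. For a suitable $C'$ the faces become mean convex. On the two supports we have $v-1=O(r)$ and $\Delta v=O(1/r)$. Since $r^{-3/2}$ is integrable, the cost is small if $s_1$, and then $r_1$, are small.

**Step 4: the angles.** In $\{r\le r_1/2\}$, replace $\alpha(z)r$ by
$$w(r,z)=\alpha(z)r+(\alpha_e-\alpha(z))\,c(r).$$
Here $c$ is concave on $[0,r_1/4]$, equal to $r$ on $[0,r_2]$, constant on $[2r_2,r_1/4]$, and cut off to $0$ on $[r_1/4,r_1/2]$. The faces stay totally geodesic in this region.

The scalar curvature there is $-2(\partial_r^2w+\partial_z^2w)/w$. For $r_2$ small enough it is bounded below independently of $r_1$, so the cost is $O(r_1^2)$. For $r\le r_2$ the metric is flat, with angle $\alpha_e$, as required. ∎

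### 5.3. Convex cores

*Proof of Theorem 1.3.* Let $K$ be the convex core, and let $K_\eta$ be its $\eta$-neighborhood. The boundary of $K_\eta$ is $C^{1,1}$, with principal curvatures at least $\tanh\eta$.

Near each particle, $\partial K$ is totally geodesic and orthogonal to the particle, see [CS, Section 2.3]. There the metric of the end is $ds^2+\cosh^2(s)\,h$, where $h$ is a hyperbolic cone metric. Mollifying the distance to $K$ away from the particles, we may assume that $\partial K_\eta$ is smooth and strictly convex, and that it is unchanged near the particles.

Double $K_\eta$ and apply Lemma 2.6. Near the particles, the mollified metrics keep the form $ds^2+w(s)h$, so they are metrics with particles. They are defined on the double of $(N,\Sigma)$, and they have the same angles as the double of $g_0$.

Theorem 1.1 gives $2\operatorname{Vol}(K_\eta)\ge2\operatorname{Vol}(g_0)$. Letting $\eta\to0$ proves the theorem. ∎

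## References

[Ab] M. Abreu, Kähler geometry of toric varieties and extremal metrics, *Internat. J. Math.* 9 (1998).

[AST] I. Agol, P. Storm, W. Thurston, Lower bounds on volumes of hyperbolic Haken 3-manifolds, *J. Amer. Math. Soc.* 20 (2007).

[BCG] G. Besson, G. Courtois, S. Gallot, Entropies et rigidités des espaces localement symétriques de courbure strictement négative, *Geom. Funct. Anal.* 5 (1995).

[Bi] Y. Bi, Dihedral rigidity for convex polytopes by smooth approximation, arXiv:2608.06320.

[BMS] F. Bonsante, G. Mondello, J.-M. Schlenker, Minimizing immersions of a hyperbolic surface in a hyperbolic 3-manifold, *Amer. J. Math.* 145 (2023).

[Br] S. Brendle, Scalar curvature rigidity of convex polytopes, *Invent. Math.* 235 (2024).

[CS] Q. Chen, J.-M. Schlenker, Hyperbolic ends with particles and grafting on singular surfaces, arXiv:1704.07167.

[Co] K. Corlette, Flat $G$-bundles with canonical metrics, *J. Differential Geom.* 28 (1988).

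[DMZ] C. Deffayet, J. Mourad, G. Zahariade, Covariant constraints in ghost free massive gravity, *J. Cosmol. Astropart. Phys.* (2013).

[ES] J. Eells, J. Sampson, Harmonic mappings of Riemannian manifolds, *Amer. J. Math.* 86 (1964).

[Gi] M. Giaquinta, *Multiple integrals in the calculus of variations and nonlinear elliptic systems*, Princeton University Press, 1983.

[Gr] M. Gromov, Dirac and Plateau billiards in domains with corners, *Cent. Eur. J. Math.* 12 (2014).

[HK] C. Hodgson, S. Kerckhoff, Rigidity of hyperbolic cone-manifolds and hyperbolic Dehn surgery, *J. Differential Geom.* 48 (1998).

[Ko] S. Kojima, Deformations of hyperbolic 3-cone-manifolds, *J. Differential Geom.* 49 (1998).

[Li] C. Li, A polyhedron comparison theorem for 3-manifolds with positive scalar curvature, *Invent. Math.* 219 (2020).

[LM] C. Li, C. Mantoulidis, Positive scalar curvature with skeleton singularities, *Math. Ann.* 374 (2019).

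[LS] C. Lecuire, J.-M. Schlenker, The convex core of quasifuchsian manifolds with particles, *Geom. Topol.* 18 (2014).

[Mc] S. McCormick, Scalar curvature, volume comparison and renormalised volume, arXiv:2612.12750.

[Mi] P. Miao, Positive mass theorem on manifolds admitting corners along a hypersurface, *Adv. Theor. Math. Phys.* 6 (2002).

[MS] S. Moroianu, J.-M. Schlenker, Quasi-Fuchsian manifolds with particles, *J. Differential Geom.* 83 (2009).

[Mü] S. Müller, Higher integrability of determinants and weak convergence in $L^1$, *J. Reine Angew. Math.* 412 (1990).

[Pe] G. Perelman, Ricci flow with surgery on three-manifolds, arXiv:math/0303109.

[Sc] R. Schoen, Variational theory for the total scalar curvature functional for Riemannian metrics and related topics, Lecture Notes in Math. 1365, Springer, 1989.

[St] D. Stern, Scalar curvature and harmonic maps to $S^1$, *J. Differential Geom.* 122 (2022).

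[Sto] P. Storm, Hyperbolic convex cores and simplicial volume, *Duke Math. J.* 140 (2007).

[To] J. Toulisse, Minimal diffeomorphism between hyperbolic surfaces with cone singularities, *Comm. Anal. Geom.* 27 (2019).

[TV] S. Trapani, G. Valli, One-harmonic maps on Riemann surfaces, *Comm. Anal. Geom.* 3 (1995).

[W1] H. Weiss, Local rigidity of 3-dimensional cone-manifolds, *J. Differential Geom.* 71 (2005).

[W2] H. Weiss, Global rigidity of 3-dimensional cone-manifolds, *J. Differential Geom.* 76 (2007).

[WXY] J. Wang, Z. Xie, G. Yu, Gromov's dihedral rigidity conjecture in dimension three, arXiv:2606.30130.

[Yo] K. Yoshida, Degeneration of 3-dimensional hyperbolic cone structures with decreasing cone angles, arXiv:1909.06622.
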